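\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}

\title[A sharp quantum phase transition]{A sharp quantum phase transition for Ising spin systems with non-stoquastic perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

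\begin{document}

\begin{abstract}
A system of spins $1/2$ on $\Z^d$, $d\geq 1$, is considered at zero temperature. Its Hamiltonian is that of the Ising model in a transverse field, with coupling $J$, plus a weak translation invariant interaction of finite range. The latter is only required to be real and spin-flip symmetric, so the model may be frustrated and may have a sign problem. We prove that, in any prescribed compact range of couplings around the unperturbed critical value, there is exactly one critical point $J_c$. For every $J<J_c$, the ground state on a torus is unique and has a spectral gap bounded below uniformly in the volume. In infinite volume this gap is at most $C(J_c-J)^{1/2}$. For every $J>J_c$, all translation invariant ground states have long-range order. The proof is based on an exact representation of the model by a positive percolation measure, which need not satisfy the FKG lattice condition but is shown to satisfy the FKG inequality.
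\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much is known about quantum spin systems deep inside their phases, and little about how these phases meet. Near a classical or a frustration-free Hamiltonian, expansions and stability theorems yield a spectral gap or symmetry breaking \cite{BKU,DFF,MZ,Ya}. Such results stay away from quantum critical points. The basic example where the transition itself is understood in every dimension is the Ising model in a transverse field. Bj\"ornberg and Grimmett \cite{BG} proved that its transition is sharp, see also Crawford and Ioffe \cite{CI}: one value of the coupling separates exponential decay of correlations from long-range order. These proofs rely on a path integral whose weights are positive and ferromagnetic. An arbitrarily weak term of the wrong sign destroys this structure.

Universality predicts that a weak symmetric term only shifts the critical point. In particular, it should create neither an intermediate gapless phase nor a re-entrant transition. To our knowledge, for $d\geq2$ even this part of the prediction has been open. In the present work we prove it for the Hamiltonians
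\begin{equation}\label{H}
H=-J\sum_{\langle xy\rangle}\sigma^3_x\sigma^3_y-\sum_x\sigma^1_x+\sum_Y V_Y ,
\end{equation}
where $\sigma^1,\sigma^2,\sigma^3$ are the Pauli matrices and $V$ is any sufficiently weak local interaction which is real, translation invariant and invariant under the spin flip. For instance, one may add
\[
a\sum_{\langle xy\rangle}\sigma^1_x\sigma^1_y+a'\sum_{\langle xy\rangle}\sigma^2_x\sigma^2_y
\qquad\text{or}\qquad a\sum_x\sigma^3_x\sigma^3_{x+2e_1},
\]
with small $a,a'$ of either sign. This gives the strongly anisotropic XYZ model in a transverse field and the quantum ANNNI model, respectively. The operator (\ref{H}) may have positive off-diagonal entries, i.e., it need not be \emph{stoquastic}.

Our argument has five steps.
\begin{itemize}
\item[(a)] We fix a small time step $1/M$ and represent the model exactly by a positive measure on bond configurations in $d+1$ dimensions. It is a random-cluster measure multiplied by $e^U$, where $U$ is a quasi-local potential of size $M^{-2}$ and of no definite sign. This potential accounts both for $V$ and for the discretization error.
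\item[(b)] We prove that the FKG inequality survives all such perturbations of size up to $1/(4M)$. For this, two copies of the measure are written as a positive mixture of measures that are perturbed only in isolated blocks.
\item[(c)] We prove a decision tree inequality for these measures, although their conditional distributions need not be monotone. It gives a sharp percolation threshold.
\item[(d)] A Perron--Frobenius argument for two copies of the quantum system shows that the lowest excitation is odd under the spin flip. It also bounds the derivative of the gap.
\item[(e)] We identify the percolation threshold with the point at which the gap closes and order sets in.
\end{itemize}
Sect.~2 collects the facts on polymers and associated measures that we use. The result is Theorem \ref{main}, stated and discussed in Sect.~3. Steps (a) to (e) occupy Sects.~4 to 8, one section each.

\section*{Notations}

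\subsection*{Sets and spaces}
\begin{itemize}
\item $\Lambda=\Lambda_N=(\Z/N\Z)^d$. Distances are taken in the maximum norm. A \emph{polymer} is a nonempty finite set connected by nearest neighbor bonds. By $Y^+$ we denote the set $Y$ together with its nearest neighbors.
\item Operators act on functions of $s\in\{-1,1\}^\Lambda$, with the scalar product given by the uniform average. Here $\sigma^3_x$ multiplies by $s_x$ and $\sigma^1_x$ reverses $s_x$. The words \emph{even} and \emph{odd} refer to $s\mapsto-s$.
\end{itemize}

\subsection*{Functions, measures, operators}
\begin{itemize}
\item For a family $z=(z_i)$ of numbers, functions or operators, where $z_i$ is attached to a polymer $Y_i$, we set
\[
\|z\|_\kappa=\sup_x\sum_{i:\,Y_i\ni x}e^{\kappa|Y_i|}\|z_i\|,\qquad \kappa\geq0 .
\]
On the right stands the supremum or operator norm. Mostly the index is the polymer itself.
\item We write $\mu(F)=\int F\,d\mu$, and $\mu\leq\mu'$ means stochastic domination. For a function of $y\in\{0,1\}^E$, we set $\nabla_iF=F|_{y_i=1}-F|_{y_i=0}$.
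\item The letters $c,C$ denote positive constants that may change from line to line. They never depend on the volume, on $J$ or on $V$. Until $M$ is fixed in subsect.~\ref{aux}, they do not depend on $M$ either.
\end{itemize}

\section{Preliminaries}

\subsection{Polymer expansions}
We work on a finite torus. For activities $z=(z_X)$, let $\Xi(z)$ be the sum of $\prod_{X\in\mathcal F}z_X$ over all families $\mathcal F$ of pairwise disjoint polymers. A family of polymers is called \emph{linked} if its intersection graph is connected.

\begin{proposition}\label{poly}
Let $\kappa\geq0$.
\begin{itemize}
\item[(a)] Let numbers $w_i\geq0$ be attached to polymers $Y_i$. Let $w^*_X$ be the sum of $\prod_i(e^{w_i}-1)$ over the linked subfamilies with union $X$. If $\|w\|_{\kappa+1}\leq1/2$, then $\|w^*\|_\kappa\leq2\|w\|_{\kappa+1}$.
\item[(b)] If the $z_X$ are complex functions with $\|z\|_{\kappa+1}\leq1$, then $\Xi(z)=\exp\sum_XU_X$. Here $U_X$ is an absolutely convergent power series with real coefficients in $z_Y$, $Y\subset X$, and $\|U\|_\kappa\leq\|z\|_{\kappa+1}$. In particular, $\Xi(z)>0$ for real $z$ with $\|z\|_1\leq1$.
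\end{itemize}
\end{proposition}
\begin{proof}
(a) Set $v_i=e^{\kappa|Y_i|}(e^{w_i}-1)$, so that $\|v\|_1\leq2\|w\|_{\kappa+1}\leq1$. Let $f_i^{(n)}$ be the sum of $\prod_j v_j$ over the linked subfamilies that contain $i$ and have at most $n$ members. Removing $i$ leaves linked families each of which meets $Y_i$. Hence $f_i^{(n+1)}\leq v_i\exp\sum_{j:Y_j\cap Y_i\neq\emptyset}f^{(n)}_j$. By induction $f_i^{(n)}\leq v_ie^{|Y_i|}$, which gives the claim.

(b) This is the Koteck\'y--Preiss theorem \cite{KP}. In the present form it follows from \cite[Theorem 1]{Ue} and the first inequality in its proof, applied with the weights $e^{\kappa|X|}\|z_X\|$ and $a(X)=\|z\|_{\kappa+1}|X|$.
\end{proof}

\subsection{Associated measures}
A probability measure $\mu$ on $\{0,1\}^E$, $E$ finite, is \emph{associated} if $\Cov(F,G)\geq0$ for all increasing $F,G$. In that case $\mu\leq\mu'$ whenever $d\mu'/d\mu$ is increasing. By Strassen's theorem, $\mu\leq\mu'$ yields an ordered coupling.

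A strictly positive $\mu$ satisfies the \emph{lattice condition} if $\nabla_i\nabla_j\log\mu\geq0$ for $i\neq j$. Then $\mu$ is associated, and so are its conditional distributions given the coordinates $y_S$, $S\subset E$. Moreover, $\mu(F|y_S)$ is increasing if $F$ is, see \cite[Chapter 2]{Gr}. For increasing $F,G$, both summands in
\begin{equation}\label{split}
\Cov(F,G)=\mu\big(\Cov(F,G\,|\,y_S)\big)+\Cov\big(\mu(F|y_S),\mu(G|y_S)\big)
\end{equation}
are therefore nonnegative.

\begin{proposition}\label{piv}
Let $\mu$ be associated, let $F$ be increasing, and let $\mu(y_i=a)\leq1/2$. Then $\mu(\1_{y_i=a}\nabla_iF)\leq4\Cov(F,y_i)$.
\end{proposition}
\begin{proof}
Put $t=\mu(y_i)$. The function $F-(y_i-t)\nabla_iF=tF|_{y_i=1}+(1-t)F|_{y_i=0}$ is increasing. Thus $\Cov(F,y_i)\geq\mu((y_i-t)^2\nabla_iF)$. It remains to note that $|a-t|\geq1/2$.
\end{proof}

\section{The Statement}

\subsection{The Hamiltonian}
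\begin{definition}\label{Vdef}
By $\mathcal V$ we denote the space of translation invariant families $V=(V_Y)$, indexed by the polymers of $\Z^d$, with the following properties. Each $V_Y$ is a real symmetric matrix that acts on the spins in $Y$ and commutes with $\prod_{x\in Y}\sigma^1_x$. Up to translations, only finitely many $V_Y$ are nonzero.
\end{definition}
We consider (\ref{H}) on $\Lambda_N$ for $N\geq N_0(V)$, where $N_0(V)$ is $40$ plus twice the largest $|Y|$ with $V_Y\neq0$. Let $\Delta_N(J)$ be the difference of its two lowest eigenvalues, counted with multiplicity.

By $\mathcal G_J$ we denote the set of translation invariant ground states of the infinite system. These are the translation invariant states $\varpi$ that minimize the energy per site, see \cite[Sect.~6.2]{BR}. All limit points, as $N\to\infty$, of ground states on $\Lambda_N$ belong to $\mathcal G_J$. So do the limit points of Gibbs states on $\Lambda_N$ whose temperatures tend to zero.

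For $V=0$, there is $J_*\in(0,\infty)$ such that the spontaneous magnetization $\max_{\varpi\in\mathcal G_J}\varpi(\sigma^3_0)$ is zero for $J<J_*$ and positive for $J>J_*$, see \cite[Sect.~1]{BG}.

\subsection{Formulating the result}
\begin{theorem}\label{main}
Let $d\geq1$, and let $I\subset(0,\infty)$ be a compact interval with $J_*$ in its interior. There exist $\kappa,\varepsilon,c,C>0$, depending on $d$ and $I$ only, with the following property. For each $V\in\mathcal V$ with $\|V\|_\kappa<\varepsilon$, there is a point $J_c$ in the interior of $I$, with $|J_c-J_*|\leq C\|V\|_\kappa$, such that for $J\in I$ the following holds.
\begin{itemize}
\item[(i)] For all $N\geq N_0(V)$, the ground state on $\Lambda_N$ is unique and is a strictly positive function of $s$.
\item[(ii)] If $J<J_c$, then there is $\gamma>0$ such that $\Delta_N(J)\geq\gamma$ for all $N\geq N_0(V)$, and
\[
0\leq\varpi(\sigma^3_0\sigma^3_x)\leq e^{-\gamma|x|},\qquad\varpi\in\mathcal G_J,\quad x\in\Z^d .
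\]
\item[(iii)] If $J>J_c$, then for every $\varpi\in\mathcal G_J$ and $L\geq1$,
\begin{equation}\label{LRO}
(2L+1)^{-2d}\sum_{|x|,|y|\leq L}\varpi(\sigma^3_x\sigma^3_y)\geq c^2(J-J_c)^2 .
\end{equation}
Every extreme point of $\mathcal G_J$ satisfies $|\varpi(\sigma^3_0)|\geq c(J-J_c)$.
\item[(iv)] $\limsup_{N\to\infty}\Delta_N(J)\leq C\max\{J_c-J,0\}^{1/2}$.
\end{itemize}
\end{theorem}

\subsection{Comments}
The threshold $\varepsilon$ does not depend on the distance from $J$ to the critical point. In (ii) the perturbation may thus be arbitrarily large compared with the gap. For $V=0$, sharpness is the theorem of \cite{BG}, see also \cite{CI}. It extends the classical theorem of Aizenman, Barsky and Fern\'andez \cite{ABF}.

For general $V$, the regions of very small and very large $J$ are covered by \cite{Ya,MZ} and \cite{BKU,DFF}, respectively. The recent proof of robust symmetry breaking in \cite{YL} also works away from the critical field. For weak perturbations of the classical \emph{planar} Ising model, much finer information at the critical point is available \cite{GGM,AGG,OAI}. Those results are specific to two dimensions.

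Our $\varepsilon$ is very small, and the assumption that $V$ is real is essential for the proof. We make no claim on the magnetization at $J_c$, or on the gap above the two ground states for $J>J_c$.

Several ingredients have known prototypes. The unperturbed random-cluster representation is that of \cite{ES,AKN}. The mixture in Sect.~5 uses Shearer's distribution \cite{Sh,SS}; a decomposition of similar spirit shows in \cite{BLMT} that high temperature Gibbs states are separable. Association of the terms of the mixture is deduced by the dynamical argument of Harris \cite{Ha}. In Sect.~6 we adapt the proof by Duminil-Copin, Raoufi and Tassion \cite{DRT} of the OSSS inequality \cite{OSSS} for monotonic measures, as well as their derivation of sharpness from it. Another weakening of monotonicity is used in \cite{PV}. The complex variables of Sect.~7 are in the spirit of Dunlop \cite{Du}. They give a form of the Lebowitz inequality \cite{Le}, and the two conclusions drawn there go back, for $\phi^4$ fields, to Spencer \cite{Sp} and to Glimm and Jaffe \cite{GJ}.

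\section{The Random-Cluster Representation}

\subsection{The space-time graph}
Let $M$ be a large integer, $\delta=1/M$, and let $T\geq40$ be an integer. Consider the nearest neighbor graph on $\Lambda\times\Z/MT\Z$. Edges in the last direction are \emph{vertical}, the others are \emph{horizontal}. For $\alpha=(x,k)\in\Lambda\times\Z/T\Z$, the \emph{cell} $\alpha$ consists of the vertices $(x,j)$, $kM\leq j<(k+1)M$, and of the $(d+1)M$ edges that leave them in the positive directions. The cells form a torus, and so we may speak of polymers of cells.

In a configuration $\omega$, the edge $e$ is open if $\omega_e=1$ and closed if $\omega_e=0$. Let $|\omega|_X$ be the number of open edges in the set of cells $X$, let $|\omega|$ be their total number, and let $\cl(\omega)$ be the number of open clusters. A \emph{mark} is an open horizontal edge or a closed vertical edge, and $n_e$ is the indicator of a mark at $e$.

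For a set of cells $D$ and a configuration $\eta$ outside $D$, we consider the probability measures
\begin{equation}\label{class}
\phi(\omega)\propto2^{\cl(\omega\cup\eta)}\prod_{e\in D}\lambda_e^{n_e}\,\exp\sum_{X\subset D}U_X(\omega),
\end{equation}
where $\lambda_e>0$ and $U_X$ is a real function of the edges in the polymer $X$. For $U=0$, they satisfy the lattice condition \cite[Chapter 3]{Gr}.

It is convenient to rescale the Hamiltonian. Set $g=J^{1/2}$, $h=J^{-1/2}$, and
\[
\widetilde H=hH=-\sA-\sB+h\sum_YV_Y,\qquad\sA=h\sum_x\sigma^1_x,\qquad\sB=g\sum_{\langle xy\rangle}\sigma^3_x\sigma^3_y .
\]
The edge weights corresponding to $\widetilde H$ will be
\begin{equation}\label{lam}
\lambda_e=e^{2\delta g}-1\quad(e\text{ horizontal}),\qquad\lambda_e=(e^{2\delta h}-1)/2\quad(e\text{ vertical}).
\end{equation}
We fix $b=b(I)$ such that they lie in $[2\delta/b,b\delta/2]$ for all $J\in I$ and all $M$.

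\subsection{Constructing the measure}
\begin{lemma}\label{rep}
For each $\kappa_1\geq0$, there are $\kappa$ and $C$ such that the following holds for all sufficiently large $M$. If $J\in I$, $\|V\|_\kappa<M^{-2}$ and $N\geq N_0(V)$, then there is a measure $\phi=\phi_{J,V}$ of the form (\ref{class}), (\ref{lam}) on all cells, invariant under their translations, such that
\begin{equation}\label{two}
\frac{\Tr\big(\sigma^3_xe^{-n\widetilde H}\sigma^3_ye^{-(T-n)\widetilde H}\big)}{\Tr e^{-T\widetilde H}}=\phi\big((x,0)\leftrightarrow(y,nM)\big),\qquad n=0,\dots,T-1 .
\end{equation}
Its potential satisfies
\begin{equation}\label{Ubd}
\|U^{J,V}\|_{\kappa_1}\leq CM^{-2},\qquad\|U^{J,V}-U^{J',V'}\|_0\leq CM^{-2}|J-J'|+C\|V-V'\|_\kappa .
\end{equation}
\end{lemma}

\begin{proof}
\underline{One time step}. Set $P(t)=e^{t\sB/2}e^{t\sA}e^{t\sB/2}$ and $R(t)=e^{\delta\sB/2}P(t)^{-1}e^{-t\widetilde H}e^{-\delta\sB/2}$. Then
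\[
\mathsf T:=e^{\delta\sB/2}e^{-\delta\widetilde H}e^{-\delta\sB/2}=e^{\delta\sB}e^{\delta\sA}R(\delta).
\]
Moreover, $R(0)=1$ and $R'=WR$, where
\[
W(t)=e^{\delta\sB/2}P^{-1}\Big(\sA+\sB-P'P^{-1}-h\sum_YV_Y\Big)Pe^{-\delta\sB/2}.
\]
Each of $\sA$, $\sB$ is a sum of commuting local terms. Conjugation by $e^{t\sA}$ or $e^{t\sB}$, $|t|\leq1$, therefore takes an operator supported in $Y$ to one supported in $Y^+$. It multiplies the norm by at most $e^{C|Y|}$. In particular,
\[
P'P^{-1}=\tfrac12\sB+e^{t\sB/2}\sA e^{-t\sB/2}+\tfrac12e^{t\sB/2}e^{t\sA}\sB e^{-t\sA}e^{-t\sB/2}
\]
is a sum of terms of bounded range with bounded second derivatives. At $t=0$ this sum equals $\sA+\sB$, and its derivative is $\frac12[\sB,\sA]+\frac12[\sA,\sB]=0$. We apply Taylor's formula with integral remainder to each term. This gives $W(t)=\sum_YW_Y(t)$, where $W_Y(t)$ is real, is supported in $Y$ and commutes with the spin flip. Set $w_Y=\sup_{0\leq t\leq\delta}\|W_Y(t)\|$. For any $\kappa_2$ there are $\kappa$ and $C$ such that
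\begin{equation}\label{wbd}
\|w\|_{\kappa_2}\leq C(\delta^2+\|V\|_\kappa).
\end{equation}

\underline{One unit of time}. For a path $s=(s_0,\dots,s_M)$ of spin configurations, let
\[
\beta(s)=\prod_{j=0}^{M-1}e^{\delta\sB(s_j)}\,e^{\delta\sA}(s_j,s_{j+1}).
\]
Expand each $R(\delta)$ in $\mathsf T^M$ into its Dyson series, and group the terms according to the set of those $Y$ that occur. Split this set into components $\mathcal Y$, for each of which the family $(Y^+)_{Y\in\mathcal Y}$ is linked. The spins outside all the $Y$ are changed by $e^{\delta\sA}$ only, and we insert their paths. Once these paths are given, the matrix element factorizes over the components.

Consider a component $\mathcal Y$ with union $Z$, and put $X=Z^+$. Let $\sA_Z$ and $\sB_Z$ consist of those terms of $\sA$ and $\sB$ that meet $Z$. The factor $F_{\mathcal Y}$ of this component is a function of $s_0,s_M$ on $Z$ and of the paths on $X\setminus Z$. Define
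\[
K_{\mathcal Y}(s)=F_{\mathcal Y}(s)\,\exp\Big(-\delta\sum_{j=0}^{M-1}\sB_Z(s_j)\Big)\Big/e^{\sA_Z}(s_0,s_M),
\]
and let $K_X$ be the sum of all $K_{\mathcal Y}$ with the given $X$. In the product $\beta K_{\mathcal Y}$ the bonds that meet $Z$ cancel, and summation over the paths on $Z$ cancels the denominator. Hence
\begin{equation}\label{slab}
\mathsf T^M(s_0,s_M)=\sum_{s_1,\dots,s_{M-1}}\beta(s)\,\Xi(K(s)).
\end{equation}

Each $K_X$ is an even function of the paths on $X$. Let $|\cdot|_*$ denote the sum of the moduli of the coefficients in the expansion into products of distinct spins. This norm is submultiplicative, and $|e^{\pm\delta gs_xs_y}|_*=e^{\delta g}$. In $F_{\mathcal Y}$, write the factor of each bond leaving $Z$ as $\cosh\delta g+s_xs_y\sinh\delta g$. Every resulting term is a product of spins outside $Z$ times a matrix element of a product of operators on $Z$. We bound the latter by the product of their norms, and use that $|f|_*\leq2^{|Z|}\sup|f|$ for a function $f$ of $2|Z|$ spins. Since the total time is $M\delta=1$, this gives $|K_{\mathcal Y}|_*\leq e^{C|X|}\prod_{Y\in\mathcal Y}(e^{w_Y}-1)$. Thus
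\begin{equation}\label{Kbd}
|K_X|_*\leq e^{C|X|}w^*_X ,
\end{equation}
where $w^*$ is as in Proposition \ref{poly}, with $w_Y$ attached to $Y^+$.

\underline{Passing to edges}. Let $s_e$ be the product of the spins at the ends of $e$. Set $p=1-e^{-2\delta g}$ and $t=\tanh\delta h$. Up to a constant, $\beta(s)$ is the sum of $\prod_e\lambda_e^{n_e}$ over all $\omega$ such that $s_e=1$ on the open edges. Given $s$, the edges are then independent. Those with $s_e=-1$ are closed. The others are open with probability $p$ if horizontal, and $1-t$ if vertical. Denote the corresponding expectation by $E_s$. We construct a function $\widehat K_X$ of the edges over $X$ such that
\begin{equation}\label{est}
E_s\widehat K_X=K_X(s),\qquad\|\widehat K_X\|\leq e^{C|X|}|K_X|_* .
\end{equation}

For a vertical $e$, let $v_e=e^{2\delta h}$ if $e$ is open and $v_e=-1$ otherwise. Then $E_sv_e=s_e$.

For a bond $xy$, let $e_j$ be the horizontal edge over it at time $j$, $0\leq j<M$. Let $j_*$ be the first $j$ for which $e_j$ is open, and $j_*=M$ if there is none. Let $\chi_j$ be the product of $s_e$ over the vertical edges over $x$ and $y$ between the times $0$ and $j$. Put
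\[
\hat s_{xy}=\sum_{j=0}^{M-1}\chi_j\Big[\Big(1-(j+1)\delta+\frac{2\delta}p\Big)\1_{j_*=j}-\delta\1_{j_*\geq j}\Big].
\]
The moduli of the brackets add up to at most $2+2\delta/p\leq C$. Write $a_j=(1+s_{e_j})/2$ and $q_j=E_s\1_{j_*\geq j}$. Then $\chi_j=s_{e_0}(2a_j-1)$ and $q_{j+1}=q_j(1-pa_j)$. Therefore
\begin{align*}
E_s\hat s_{xy}&=s_{e_0}\sum_jq_j\big[\delta+(1-(j+1)\delta)pa_j\big]\\
&=s_{e_0}\sum_j\big[(1-j\delta)q_j-(1-(j+1)\delta)q_{j+1}\big]=s_{e_0}.
\end{align*}

A product of an even number of spins over $X$ equals a product of vertical $s_e$ times a product of an even number of spins at time $0$. Since $X$ is connected, the latter is the product of $s_{e_0}$ over some set of bonds in $X$. Replace each of these $s_{e_0}$ by $\hat s_{xy}$ and expand. Then reduce by $s_e^2=1$, and replace each remaining vertical $s_e$ by $v_e$. By independence, the result has the required expectation. It is bounded by $C^{d|X|}e^{2h|X|}$. We average over the choice of the set of bonds, which keeps translation invariance, and extend by linearity. This proves (\ref{est}).

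\underline{Conclusion}. For disjoint $X$, the $\widehat K_X$ are independent under $E_s$. Hence $E_s\Xi(\widehat K)=\Xi(K(s))$. By (\ref{wbd}), (\ref{Kbd}), (\ref{est}) and Proposition \ref{poly}(a), a large enough $\kappa_2$ gives $\|\widehat K\|_{\kappa_1+1}\leq CM^{-2}$. For large $M$, Proposition \ref{poly}(b) yields $\Xi(\widehat K)=\exp\sum_XU_X$, with real $U_X$ obeying the first bound in (\ref{Ubd}). We use this potential in each of the $T$ layers of cells. Since $\sB$ is diagonal, $e^{-\widetilde H}$ may be replaced by $\mathsf T^M$ in (\ref{two}). Now (\ref{two}) follows from (\ref{slab}) by summing over the spins.

The formulas defining $\widehat K$ are analytic in $J$ and $V$. Their bounds remain valid for $J$ in a fixed complex neighborhood of $I$, and for $V$ in the complexification of $\mathcal V$ with $\|V\|_\kappa<2M^{-2}$. Cauchy's estimate then gives the second bound in (\ref{Ubd}).
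\end{proof}

\section{Association}

\subsection{Blocks}
Divide each coordinate cycle of the torus of cells into intervals of lengths between $10$ and $20$. Products of such intervals are called boxes. For a polymer $X$, let $[X]$ be the union of the boxes that meet $X$. Let $\bar X$ be the set of cells within distance $3$ of $[X]$. Then $|\bar X|\leq26^{d+1}|X|$.

A \emph{block} $B$ is the union of a linked family $(\bar X_i)$. Its \emph{core} $B^\circ=\bigcup_i[X_i]$ is the union of the boxes contained in $B$. Two boxes within distance $6$ are within distance $1$. Hence $B^\circ$ is connected by steps of length $1$ in the maximum norm.

\begin{lemma}\label{FKG}
There is $\kappa_0=\kappa_0(d,b)$ such that the following holds for all sufficiently large $M$. Let $\phi$ be as in (\ref{class}), with arbitrary $D$, $\eta$ and $\lambda_e\in[\delta/b,b\delta]$. Assume that $U_X=0$ unless $\bar X\subset D$, and that $\|U\|_{\kappa_0}\leq1/(4M)$. Then $\phi$ is associated.
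\end{lemma}

The proof uses pairs $(\omega,\omega')$. We order them by taking $\omega_f$ and $1-\omega'_f$, for all edges $f$, as the coordinates $y_i$. A coordinate is called marked if its edge carries a mark in its copy.

In the core of each block $B$ we fix a horizontal edge $e=e_B$ whose time is a multiple of $M$, and set
\[
\ell_B=\1_{\omega_e\neq\omega'_e}+\delta\,\1_{\omega_e=\omega'_e}.
\]
The product of two measures (\ref{class}) with $U=0$ satisfies the lattice condition in the coordinates $y_i$. This remains true after multiplication by $\ell_B$, which couples the two copies.

\subsection{A single block}
\begin{lemma}\label{block}
There is $C_1=C_1(d,b)$ such that the following holds for large $M$. Take two measures (\ref{class}) on a block $B$, with $U=0$, $\lambda_f\in[\delta/b,b\delta]$ and any boundary conditions. Let $\nu$ be their product multiplied by $\ell_B$ and normalized. If $K$ depends only on the coordinates in the core and $|K|\leq e^{-C_1|B|}$, then the probability measure proportional to $(1+K)\nu$ is associated.
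\end{lemma}

\begin{proof}
Put $\xi=\omega_e$ and $\xi'=1-\omega'_e$. At any other coordinate, the odds of a mark given all the remaining coordinates lie in $[\delta/(2b),2b\delta]$. Given all coordinates but $\xi,\xi'$, the values $(0,0)$, $(1,0)$, $(0,1)$ of $(\omega_e,\omega'_e)$ have weights of order $\delta$. The value $(1,1)$ has weight of order $\delta^3$. In particular, with or without this conditioning,
\begin{equation}\label{link}
\nu(\xi\,|\,\xi'=1)-\nu(\xi\,|\,\xi'=0)\geq c .
\end{equation}

\underline{A cycle through two edges}. Let $f\neq e$ be an edge of the core, and $l=\lfloor M/30\rfloor$. We construct $r\leq C|B|$ disjoint sets of $l$ edges in $B\setminus\{e,f\}$ with the following property. Suppose each set carries exactly one mark and there are no other marks in $B\setminus\{e,f\}$. Then the ends of $e$ are connected without using $e$ if and only if $f$ is open, whatever the configuration outside $B$.

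Choose $j_0\in\{\lfloor M/3\rfloor,\lfloor2M/3\rfloor\}$ such that all times $kM+j_0$ are at distance more than $M/7$ from $e$ and $f$. In each cell $(x,k)$ within distance $2$ of $B^\circ$, call the vertical segment of length $2l$ centered at $(x,kM+j_0)$ a node. The $l$ vertical edges just above a node form a window, and so do those just below it. Horizontally adjacent nodes are joined by a bar, to which we assign a window of $l$ horizontal edges between them. Vertically adjacent nodes are joined by a bar consisting of the vertical path between them. Such a bar has a window at each end. Neither $e$ nor $f$ lies in a node or a window.

The graph of nodes and bars is $2$-connected. Indeed, it is covered by the cubes of side $5$ centered in $B^\circ$. These are $2$-connected since $d+1\geq2$, and two of them with adjacent centers share at least two nodes.

The edge $e$ joins interior points of two vertical bars. Subdivide these bars there, and add $e$ as a new bar. Do the same with $f$ if it is horizontal. If $e$ and $f$ are attached to the same bar, regard the piece between the two points of attachment as one vertex. If $f$ is vertical, it lies on one of the bars, possibly a subdivided one. The graph is still $2$-connected, so it has a cycle through $e$ and $f$.

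As our $r$ sets we take the horizontal windows on this cycle and the vertical windows not on it. With the marks placed as described and $e,f$ open, the cluster of $e$ consists of the cycle and some dangling vertical segments. All edges incident to this cluster lie in $B$. This proves the stated property.

\underline{A strictly increasing function}. Let $S$ be a random set that contains each coordinate of the core other than $\xi,\xi'$ independently with probability $1/2$. Define the increasing function
\[
G=\xi+\nu(\xi\,|\,\xi')+\mathbb E_S\,\nu(\xi\,|\,y_S).
\]
By (\ref{split}), for every increasing $F$,
\begin{equation}\label{G1}
\Cov(F,G)\leq3\Cov(F,\xi).
\end{equation}
We claim that, for each coordinate $i$ of the core and each $y$ with $n$ marks,
\begin{equation}\label{G2}
\nabla_iG(y)\geq2^{-n}e^{-C|B|}.
\end{equation}
For the coordinate $\xi$ this is evident, and for $\xi'$ it follows from (\ref{link}). Otherwise, let $f$ be the edge of $i$. With probability at least $2^{-n-1}$, the set $S$ contains $i$ and no other marked coordinate of $y$. For such $S$, let $\nu_S$ be $\nu$ conditioned on having no marks in $S\setminus\{i\}$. Then
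\[
\nabla_i\,\nu(\xi\,|\,y_S)=\frac{\Cov_{\nu_S}(\xi,y_i)}{\Var_{\nu_S}(y_i)}\geq\frac c\delta\Cov_{\nu_S}(\xi,y_i).
\]
Let $\mathcal W$ be the event that the copy to which $i$ belongs has its marks placed as in the previous step. Condition on all coordinates but $y_i,\xi,\xi'$. On $\mathcal W$, opening $f$ in that copy doubles the odds that $e$ is open in it. So the conditional covariance of $\xi$ and $y_i$ is at least $c\delta$; if $i$ belongs to the second copy, we use (\ref{link}) here. By (\ref{split}), $\Cov_{\nu_S}(\xi,y_i)\geq c\delta\,\nu_S(\mathcal W)$.

The event $\mathcal W$ consists of $l^r$ placements of marks. Under the above condition on $S$, each of them avoids $S$ with probability at least $2^{-r}$. It then has $\nu_S$-probability at least $(c\delta)^r(1+2b\delta)^{-(d+1)M|B|}$. Since $l\delta\geq c$, the mean of $\nu_S(\mathcal W)$ is at least $e^{-C|B|}$. This proves (\ref{G2}).

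\underline{Conclusion}. Let $\mathcal A$ be an increasing event of the core with $0<\nu(\mathcal A)\leq1/2$. Couple $y\leq y'$ on the core, with laws $\nu$ and $\nu(\cdot|\mathcal A)$. With probability at least $1/2$ we have $y\notin\mathcal A$, and then $y\neq y'$. By Markov's inequality, with probability at least $3/4$ there are at most $C|B|$ marks in $y$. Hence (\ref{G2}) gives $\nu(G|\mathcal A)-\nu(G)\geq e^{-C|B|}$. If $1/2<\nu(\mathcal A)<1$, we argue in the same way with $\nu(\cdot|\mathcal A^c)\leq\nu$. In both cases (\ref{G1}) yields $\Cov(\1_{\mathcal A},\xi)\geq e^{-C|B|}\Var\1_{\mathcal A}$.

For two increasing events of the core, we condition on $\xi$ in (\ref{split}) and get
\[
\Cov(\1_{\mathcal A},\1_{\mathcal A'})\geq\frac{\Cov(\1_{\mathcal A},\xi)\Cov(\1_{\mathcal A'},\xi)}{\Var\xi}\geq\vartheta\Var\1_{\mathcal A}\Var\1_{\mathcal A'},\qquad\vartheta=e^{-C|B|}.
\]
Let $p_{11},p_{10},p_{01},p_{00}$ be the joint distribution of the two indicators. The covariance equals $p_{11}p_{00}-p_{10}p_{01}$, and $p_{10}p_{01}\leq\Var\1_{\mathcal A}\Var\1_{\mathcal A'}$ by association. Thus $p_{11}p_{00}\geq(1+\vartheta)p_{10}p_{01}$. If $|K|\leq\vartheta/8$, the inequality $p_{11}p_{00}\geq p_{10}p_{01}$ persists under $(1+K)\nu$. The marginal of this measure on the core is therefore associated. Its conditional distributions given the core are those of $\nu$. Both summands in (\ref{split}) are then nonnegative.
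\end{proof}

\subsection{Proving Lemma \ref{FKG}}
Expand $\prod_X[1+(e^{U_X(\omega)+U_X(\omega')}-1)]$, and group the $X$ into families for which $(\bar X)$ is linked. This gives
\[
\exp\sum_X\big(U_X(\omega)+U_X(\omega')\big)=\Xi(K).
\]
Here $K_B$ is indexed by the blocks $B\subset D$, depends only on the core, and is symmetric in $\omega,\omega'$. Omit the blocks with $K_B=0$, and put
\[
z_B=Me^{C_1|B|}\|K_B\|,\qquad\kappa_0=26^{d+1}(C_1+2).
\]
By Proposition \ref{poly}(a), $\|z\|_1\leq4M\|U\|_{\kappa_0}\leq1$. Substituting $K_B=z_B(1+K_B/z_B)-z_B$, we obtain
\begin{equation}\label{shearer}
\Xi(K)=\sum_{\mathcal F}\Big(\Xi_{\mathcal F}(-z)\prod_{B\in\mathcal F}z_B\Big)\prod_{B\in\mathcal F}\Big(1+\frac{K_B}{z_B}\Big).
\end{equation}
The sum is over families of disjoint blocks, and $\Xi_{\mathcal F}$ involves only the blocks disjoint from those in $\mathcal F$. By Proposition \ref{poly}(b), $\Xi_{\mathcal F}(-z)>0$. Next, with $e=e_B$, write
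\[
1+\frac{K_B}{z_B}=\ell_B(1+\widetilde K_B)+(1-\delta)\1_{\omega_e=\omega'_e=0}+(1-\delta)\1_{\omega_e=\omega'_e=1},
\]
where $\widetilde K_B=K_B/(z_B\ell_B)$ satisfies $|\widetilde K_B|\leq e^{-C_1|B|}$.

We have thus written $\phi\otimes\phi$ as a mixture of measures $\mu$ of the following kind. One starts with the product of two unperturbed measures. In some blocks it is multiplied by $\ell_B(1+\widetilde K_B)$. These blocks are disjoint, and outside them some edges are fixed at equal values in both copies. Each $\mu$ is invariant under the exchange of the copies.

Let us show that $\mu$ is associated. Partition its free coordinates into these blocks and one remaining part. The conditional distribution of each part given the others is associated, by Lemma \ref{block} or by the lattice condition. Raising a coordinate outside the part multiplies its density by an increasing function, since each $\widetilde K_B$ depends on one part only. The conditional distribution therefore increases stochastically.

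It follows that the operator $\Pi$ of resampling one part preserves increasing functions, and that $\Pi(FG)\geq\Pi F\cdot\Pi G$ for them. Both properties pass to products of such operators. The product over all parts has positive transition probabilities, so its powers converge to $\mu$. Hence $\mu(FG)\geq\mu(F)\mu(G)$.

Finally, let $F,G$ be increasing functions of one configuration. Then $F(\omega)-F(\omega')$ and $G(\omega)-G(\omega')$ are increasing in $y$, and they have mean zero under each $\mu$. Their product has nonnegative mean under each $\mu$, and hence under $\phi\otimes\phi$. The latter mean is $2\Cov_\phi(F,G)$. \hfill$\square$

\section{The Percolation Threshold}

\subsection{Auxiliary variables}\label{aux}
Lemma \ref{FKG} does not allow us to condition on edges close to the support of a term $U_X$. We therefore introduce variables $\Gamma_X\in\{0,1\}$ such that the likely value $\Gamma_X=0$ removes this term.

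Put $C_2=3b(d+1)+2$ and $\rho_X=e^{-\varkappa|X|}$. The number of polymers of size $n$ containing a given cell is at most $C^n$. So we can fix $\varkappa$ such that
\begin{equation}\label{rho}
\sum_{X:\,\bar X\ni\alpha}4\rho_Xe^{(C_2+2)|\bar X|}\leq\frac12\qquad\text{for all }\alpha .
\end{equation}
Let $\phi$ be the measure of Lemma \ref{rep} with $\kappa_1=\kappa_0+\varkappa+1$. Define
\[
a_X=2\|U_X\|,\qquad u_X=U_X+a_X(1+|\omega|_X),\qquad\hat u_X=\log\Big(1+\frac{e^{u_X}-1}{\rho_X}\Big).
\]
The functions $u_X$ and $\hat u_X$ are nonnegative and increasing. Since $|\omega|_X\leq(d+1)M|X|$, (\ref{Ubd}) gives $\|u/\rho\|_{\kappa_0}\leq C/M$. Thus, for large $M$, we have $|\hat u_X-u_X/\rho_X|\leq C\|u_X/\rho_X\|^2$, and so
\begin{equation}\label{uhat}
u_X\leq\rho_X,\qquad\|\hat u\|_0\leq1,\qquad\|\hat u-u/\rho\|_{\kappa_0}\leq CM^{-2}.
\end{equation}
Consider the measure
\[
\pi(\Gamma,\omega)\propto2^{\cl(\omega)}\prod_e\lambda_e^{n_e}\prod_Xe^{-a_X|\omega|_X}(1-\rho_X)^{1-\Gamma_X}\big(\rho_Xe^{\hat u_X}\big)^{\Gamma_X}.
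\]
Its $\omega$-marginal is $\phi$. Given $\omega$, the $\Gamma_X$ are independent, and
\begin{equation}\label{Gam}
\pi(\Gamma_X=1\,|\,\omega)=1-(1-\rho_X)e^{-u_X}\leq2\rho_X .
\end{equation}
This probability increases with $\omega$.

A \emph{record} $\fs$ prescribes $\Gamma_X$ for some $X$, and $\omega$ on some cells. These are called revealed. The record is \emph{admissible} if two conditions hold. First, $X$ is revealed whenever $\bar X$ contains a revealed cell. Second, if $\Gamma_X=1$ is prescribed, then either all cells of $\bar X$ are revealed or none is. A \emph{step} reveals one more $\Gamma_X$ or a set of cells. We use only steps all of whose outcomes are admissible. For steps of the first kind this is automatic.

\begin{lemma}\label{rec}
For large $M$, admissible records have the following properties.
\begin{itemize}
\item[(a)] The law $\phi_{\fs}$ of $\omega$ given $\fs$ is associated. Under it, the odds of a mark at an unrevealed edge, given the other edges, are at most $3b\delta\leq1$.
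\item[(b)] If $\fs\leq\fs'$ reveal the same variables, then $\phi_{\fs}\leq\phi_{\fs'}$, and $\pi(\Gamma_X=1|\fs)\leq\pi(\Gamma_X=1|\fs')\leq2\rho_X$ for unrevealed $X$.
\item[(c)] For an increasing $F(\omega)$, the quantity $\mathcal I_\alpha(\fs)=\Cov_{\phi_{\fs}}(F,|\omega|_\alpha)$ is nonnegative, and its mean does not increase under a step.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D$ be the set of unrevealed cells. Up to constants, $X$ contributes to $\log\phi_{\fs}$ the term $U_X$ if it is unrevealed, and the term $-a_X|\omega|_X$ if $\Gamma_X=0$. If $\Gamma_X=1$, it contributes
\[
(a_X/\rho_X-a_X)|\omega|_X+U_X/\rho_X+(\hat u_X-u_X/\rho_X).
\]
The terms linear in $\omega$ change each $\lambda_e$ by a factor $1+O(M^{-2})$. By admissibility, the other terms are either constant or have $\bar X\subset D$. By (\ref{Ubd}) and (\ref{uhat}), their norm $\|\cdot\|_{\kappa_0}$ is at most $CM^{-2}\leq1/(4M)$. Thus Lemma \ref{FKG} gives (a).

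In (b), the ratio of the two densities on $D$ is the product of two increasing functions. One comes from the change of the boundary condition in $2^{\cl}$, and the other is a product of factors $e^{\hat u_X}$. So (b) follows from (a) and (\ref{Gam}).

By (b), the conditional means of $F$ and $|\omega|_\alpha$ increase with the outcome of a step. The law of this outcome is associated, so their covariance is nonnegative. The identity (\ref{split}) now gives (c).
\end{proof}

From now on $M$ is fixed, so large that all the above holds and that the coefficient $CM^{-2}$ in (\ref{Ubd}) is less than $1/(8\max I)$. We assume $\|V\|_\kappa<\varepsilon\leq M^{-2}$.

By (\ref{lam}), the $J$-derivative of $\log\prod_e\lambda_e^{n_e}$ is an affine function of $\omega$, with all slopes at least $1/(2J)$. By (\ref{Ubd}), the $J$-derivative of the logarithm of the whole weight is therefore $c|\omega|$ plus an increasing function. Association and (\ref{Ubd}) then yield, for increasing $F$,
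\begin{equation}\label{mono}
\frac d{dJ}\phi_{J,V}(F)\geq c\Cov(F,|\omega|),\qquad\phi_{J,V}\leq\phi_{J',V'}\quad\text{if }J'-J\geq C\|V-V'\|_\kappa .
\end{equation}

\subsection{The variance estimate}
Let $F$ be the indicator of an increasing event. An \emph{exploration} for $F$ is a rule which, given $\omega$ on any set of revealed cells, either selects an unrevealed cell or stops. It may stop only if $F$ is determined. Let $\mathcal R_\alpha$ be events such that $\alpha$ is selected only if the revealed edges imply $\mathcal R_\alpha$.

\begin{lemma}\label{osss}
For each such exploration,
\[
\Var_\phi F\leq C\sum_{\alpha,\alpha'}e^{-\dist(\alpha,\alpha')}\phi(\mathcal R_\alpha)\Cov_\phi(F,|\omega|_{\alpha'}).
\]
\end{lemma}

\begin{proof}
Put $m(\fs)=\phi_{\fs}(F)$. We evolve a chain of admissible records $\fx=\fs^0,\fs^1,\dots,\fs^n=\fy$. All of them reveal the same variables, and consecutive ones are comparable. The length of the chain is $\sum_i|m(\fs^i)-m(\fs^{i-1})|$. Initially the chain consists of the empty record.

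\underline{One round}. Apply the exploration to $\fx$, and suppose that it selects $\alpha$. Make a duplicate $\fy'$ of $\fy$, and set $Q=\{\alpha\}$. As long as there is an unrevealed $X$ with $\bar X\cap Q\neq\emptyset$, take the first one in a fixed order, and draw independent uniform variables $t_X,t'_X\in[0,1]$. Extend each $\fs^i$ by setting $\Gamma_X=1$ exactly when $t_X\leq\pi(\Gamma_X=1|\fs^i)$. Extend $\fy'$ in the same way, using $t'_X$. If $\min\{t_X,t'_X\}\leq2\rho_X$, call $X$ flagged and add $\bar X$ to $Q$.

When this process ends, all records have $\Gamma_X=0$ for the new unflagged $X$, and $\bar X\subset Q$ for the flagged ones. So revealing $Q$ is a permitted step for every record. We perform it along the chain by gluing together ordered couplings of consecutive records, which exist by Lemma \ref{rec}(b). For $\fy'$ we perform it independently. The order between consecutive records is kept throughout the round, and each $m(\fs^i)$ is a martingale. Thus the expected length of the chain has not changed so far.

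We now prolong the chain from the extended $\fs^n$ to $\fy'$. Remove the marks of $\fs^n$ in $Q$ one at a time, in a fixed order, and then set all the new $\Gamma_X$ to zero. Do the same starting from $\fy'$. The two sequences end at the same record. We append the first sequence and the reversal of the second, and $\fy'$ becomes the new $\fy$.

\underline{The added length}. Condition on the past, on $Q$ and on the new values of $\Gamma$. Let $\fy$ be the last record at the beginning of the round, and let $\fy_Q$ be its extension in which all the new $\Gamma_X$ are zero. Let $\nu$ be the law of $\omega$ on $Q$ given $\fy_Q$, and let $m_Q(\omega)=m(\fy_Q,\omega)$.

Once $Q$ is revealed, $m$ does not depend on the $\Gamma_X$ with $\bar X\subset Q$. So the added length comes from the changes of $m_Q$ only. By (\ref{uhat}), the configuration on $Q$ from which either sequence starts has density at most $e^{|Q|}$ with respect to $\nu$. By Lemma \ref{rec}(a), erasing the marks in a fixed set of edges multiplies this bound by at most $(1+3b\delta)^{(d+1)M|Q|}$. Hence, by Proposition \ref{piv}, the mean added length is at most
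\[
2e^{(C_2-1)|Q|}\sum_{e\in Q}\nu(n_e\nabla_em_Q)\leq8e^{(C_2-1)|Q|}\sum_{\alpha'\in Q}\mathcal I_{\alpha'}(\fy_Q)\leq8e^{C_2|Q|}\sum_{\alpha'\in Q}\mathcal I_{\alpha'}(\fy).
\]
For the last inequality, note that $\pi(\fy_Q|\fy)\,\mathcal I_{\alpha'}(\fy_Q)\leq\mathcal I_{\alpha'}(\fy)$ by Lemma \ref{rec}(c), while $\pi(\fy_Q|\fy)\geq e^{-|Q|}$ by (\ref{rho}) and (\ref{Gam}).

The polymers are flagged independently, with probabilities at most $4\rho_X$. By (\ref{rho}) and Proposition \ref{poly}(a), the mean of $e^{(C_2+1)|Q|}$ is at most $C$. Since $Q$ is connected, $\dist(\alpha,\alpha')\leq|Q|$ for $\alpha'\in Q$. Given the past, the round therefore adds to the expected length at most
\begin{equation}\label{cost}
C\sum_{\alpha'}e^{-\dist(\alpha,\alpha')}\mathcal I_{\alpha'}(\fy).
\end{equation}

\underline{Summation}. Follow $\fy$ through its successive duplicates. At every step, its outcome and that of $\fx$ are conditionally independent. Hence $m(\fx)m(\fy)$ is a martingale, and $\phi_{\fx}(\mathcal R_\alpha)\,\mathcal I_{\alpha'}(\fy)$ is a nonnegative supermartingale.

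Each $\alpha$ is selected at most once, and $\phi_{\fx}(\mathcal R_\alpha)=1$ at that moment. By optional stopping and (\ref{cost}), the expected final length is bounded by the right-hand side in the lemma. At the end $m(\fx)\in\{0,1\}$, and so
\[
\Var_\phi F=\mathbb E\big[m(\fx)\big(m(\fx)-m(\fy)\big)\big].
\]
This does not exceed the expected final length.
\end{proof}

\subsection{The critical coupling}
Let $o$ be the cell at the origin. Let $\theta_n$ be the $\phi$-probability that some vertex of $o$ is connected to a cell at distance at least $n$ from $o$. Put $\Sigma_n=\theta_0+\dots+\theta_{n-1}$.

For $1\leq r\leq n$, explore the clusters of the vertices in the cells at distance exactly $r$. That is, select an unrevealed cell as long as one of its edges has an end known to lie in such a cluster. This determines the event defining $\theta_n$. We can take for $\mathcal R_\alpha$ the event that a cell within distance $1$ of $\alpha$ meets one of these clusters. Its probability is at most $3^{d+1}\theta_j$, where $j=\max\{|\dist(\alpha,o)-r|-1,0\}$. The sum of these bounds over $r$ is at most $C\Sigma_n$. Also $1-\theta_n\geq c$, since all edges incident to $o$ are closed with probability at least $c$. Averaging Lemma \ref{osss} over $r$ and using (\ref{mono}), we get
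\begin{equation}\label{diff}
\frac{d\theta_n}{dJ}\geq c\,\frac n{\Sigma_n}\,\theta_n,\qquad n\geq1 .
\end{equation}
Define
\begin{equation}\label{Jc}
\bar\Sigma_n=\sup_{N\geq N_0}\limsup_{T\to\infty}\Sigma_n,\qquad J_c(V)=\inf\Big\{J\in I:\ \limsup_{n\to\infty}\frac{\log\bar\Sigma_n(J)}{\log n}\geq1\Big\},
\end{equation}
with $\inf\emptyset=\max I$.

For fixed $N$, an entire layer of vertical edges is closed with conditional probability bounded away from zero. Then $\theta_n$ decays exponentially and $\Sigma_n$ is bounded, uniformly in $T$. In particular, $J_c$ does not change if $N_0$ is increased.

\begin{lemma}\label{sharp}
Let $J\in I$.
\begin{itemize}
\item[(a)] If $J<J_c$, there is $\gamma>0$ such that $\limsup_T\theta_n(J)\leq e^{-\gamma n}$ for all $n$ and all $N\geq N_0$.
\item[(b)] If $J>J_c$, there is a sequence of tori with $N,T\to\infty$ along which $\liminf\theta_k(J)\geq c(J-J_c)$ for every $k$.
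\end{itemize}
\end{lemma}
\begin{proof}
(a) Take $J<J_1<J_2<J_c$. Then $\bar\Sigma_n(J_2)\leq n^{1-a}$ for some $a>0$ and all large $n$. Integration of (\ref{diff}) over $[J_1,J_2]$ gives $\limsup_T\theta_n(J_1)\leq\exp(-c(J_2-J_1)n^a)$ for these $n$, uniformly in $N$. Thus $\bar\Sigma_n(J_1)$ is bounded. A second integration, over $[J,J_1]$, gives the claim.

(b) Let $J_1=(J+J_c)/2$. There is a sequence of triples $(n,N,T)$, with $n,T\to\infty$, along which $\log\Sigma_n(J_1)\geq(1-o(1))\log n$. By the remark preceding the lemma, $N\to\infty$ as well. By (\ref{diff}),
\[
\frac d{dJ}\sum_{j=1}^n\frac{\theta_j}j\geq c\sum_{j=1}^n\frac{\theta_j}{\Sigma_j}\geq c\log\Sigma_{n+1}.
\]
Integrate this over $[J_1,J]$ and use that $\sum_{j\leq n}\theta_j/j\leq k+\theta_k(1+\log n)$.
\end{proof}

\section{The Spectrum in Finite Volume}

\subsection{Positivity of the semigroup}
\begin{lemma}\label{pos}
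Let each site of $\Lambda$ carry a variable with values in a fixed finite set. Let $\mathsf a$ be an irreducible symmetric matrix on this set, with nonnegative entries. Consider
\[
\mathsf L=-\sum_x\mathsf a_x+\sum_Y(D_Y+W_Y),
\]
where $D_Y,W_Y$ are real matrices supported in $Y$, each $D_Y$ is diagonal, and $\|D\|_2\leq C_3$. There are $\tau,\kappa,\varepsilon>0$, depending only on $\mathsf a$ and $C_3$, such that all entries of $e^{-\tau\mathsf L}$ are positive whenever $\|W\|_\kappa\leq\varepsilon$.
\end{lemma}
\begin{proof}
Expand an entry of $e^{-\tau\mathsf L}$ into the Dyson series in $D$ and $W$, and divide it by the same entry of $\prod_xe^{\tau\mathsf a_x}$, which is positive. The result has the form $\Xi(z)$ with real $z$.

Consider a term in which the supports of the factors $W_Y$ have union $Z$. Insert the intermediate values of the variables outside $Z$. Their weights are nonnegative and add up to the corresponding factors of the denominator. For given values, what remains is an entry of a product of operators on $Z$. After the division it is bounded by $C(\tau)^{|Z|}\prod\|D_Y\|\prod\|W_Y\|$, where $C(\tau)\geq1$. Thus $|z_X|\leq w^*_X$ with $w_Y=\tau\|D_Y\|+\tau C(\tau)^{|Y|}\|W_Y\|$. Choose first $\tau$, and then $\kappa$ and $\varepsilon$, so that $\|w\|_2\leq1/2$. Proposition \ref{poly} gives $\Xi(z)>0$.
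\end{proof}

We enlarge $\kappa$ and decrease $\varepsilon$ so that this lemma applies in the two cases below. The first case is $\mathsf L=H$. By the Perron--Frobenius theorem, the lowest eigenvalue $E_0$ of $H$ is simple and its normalized eigenfunction $\psi_0$ is positive, hence even. We put
\[
G_N(J,x)=\langle\psi_0,\sigma^3_0\sigma^3_x\psi_0\rangle .
\]
By (\ref{two}), $G_N(J,x)=\lim_T\phi((0,0)\leftrightarrow(x,0))\geq0$.

\subsection{Two copies of the system}
Let $E_->E_0$ be the lowest eigenvalue of $H$ on odd functions, and let $\psi_-$ be a real normalized odd eigenfunction for it.

\begin{lemma}\label{spec}
We have $\Delta_N=E_--E_0$ and $\langle\psi_-,\sigma^3_0\psi_0\rangle\neq0$. Moreover,
\begin{equation}\label{gapder}
\Delta_N\sum_{x\in\Lambda}G_N(J,x)\leq C,\qquad\frac d{dJ}\Delta_N^2\geq-C .
\end{equation}
\end{lemma}

\begin{proof}
Let $H_2=H\otimes1+1\otimes H$ act on functions of $(s,s')$. Put
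\[
\zeta_x=\tfrac12\big[(1+i)s_x+(1-i)s'_x\big]\in\{1,i,-1,-i\}.
\]
The monomials $\zeta^q=\prod_x\zeta_x^{q_x}$, $q\in\Z_4^\Lambda$, form an orthonormal basis. The map $(s,s')\mapsto(s',-s)$ multiplies each $\zeta_x$ by $i$ and commutes with each local term of $H_2$. These terms therefore conserve the charge $\sum_xq_x\in\Z_4$. The exchange of the copies maps $\zeta^q$ to $\zeta^{-q}$. Combined with complex conjugation, it fixes each $\zeta^q$ and commutes with the local terms, because $V$ is real. So these terms have real entries in this basis.

Reversing $s_x$ and reversing $s'_x$ multiply $\zeta_x$ by $i$ and by $-i$, in some order. Thus $\sigma^1_x\otimes1+1\otimes\sigma^1_x$ is diagonal, with entries $2\cos(\pi q_x/2)$. Furthermore, $s_xs_y+s'_xs'_y=\zeta_x\bar\zeta_y+\bar\zeta_x\zeta_y$ moves a unit of charge along the bond $xy$, in either direction.

Fix $q^0$. Let $n$ assign an element of $\Z_4$ to each positively oriented bond, so that each site carries a variable in $\Z_4^d$. Map the basis vector labeled by $n$ to $\zeta^{q^0+\dv n}$. We construct an operator $\mathsf L$ which this map intertwines with $H_2/J$. A bond term lifts to the two shifts of $n_{xy}$ by $\pm1$, and these shifts define $\mathsf a$. The diagonal terms lift to diagonal terms. An entry of $V_Y\otimes1+1\otimes V_Y$ changes $q$ on $Y$ into some $q'$ of the same charge. Since $Y$ is connected, $q'-q=\dv n'$ for some $n'$ on the bonds of $Y$. We lift this entry to the projection onto $\{q^0+\dv n=q\text{ on }Y\}$ followed by the shift by $n'$. The lifted term is real, is supported in $Y^+$, and has norm at most $C\,16^{|Y|}\|V_Y\|$.

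Lemma \ref{pos} applies to $\mathsf L$. Hence $e^{-\tau H_2/J}$ has positive entries within each sector of fixed charge. In each sector the lowest eigenvalue of $H_2$ is thus simple, and it has an eigenvector with positive coefficients.

\underline{Charge $2$}. This sector is spanned by the antisymmetric products of even functions and the symmetric products of odd functions. The exchange of the copies preserves positivity of the coefficients. So the lowest eigenvector is symmetric, and its eigenvalue is $2E_-$. If $E_1$ is the second even eigenvalue of $H$, then $E_0+E_1$ occurs in the same sector. Therefore $E_1-E_0\geq2(E_--E_0)$, and $\Delta_N=E_--E_0$.

\underline{Charges $0$ and $1$}. In the first of these sectors the positive eigenvector is $\psi_0\otimes\psi_0$. The second is spanned by the vectors $(1+i)u\otimes v+(1-i)v\otimes u$ with $u$ odd and $v$ even. Hence $E_-$ is simple on odd functions, and the lowest eigenvector is
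\[
\Psi=(1+i)\psi_-\otimes\psi_0+(1-i)\psi_0\otimes\psi_- .
\]
It is fixed by the exchange combined with conjugation, so its coefficients are real. We choose the sign of $\psi_-$ to make them positive. Then $\Psi$ is translation invariant, and $\mathsf m=\langle\psi_-,\sigma^3_x\psi_0\rangle$ does not depend on $x$.

A product of functions with nonnegative coefficients has a nonnegative average over $(s,s')$. Direct computation shows that the average of $\Psi\,(\psi_0\otimes\psi_0)\,\bar\zeta_x$ is $2\mathsf m$. This average is strictly positive, so $\mathsf m>0$. Likewise, the average of $\Psi^2\zeta_x\zeta_y$ is
\[
4\mathsf m^2-2\big(\langle\psi_-,\sigma^3_x\sigma^3_y\psi_-\rangle-\langle\psi_0,\sigma^3_x\sigma^3_y\psi_0\rangle\big)\geq0 .
\]
Summation over the bonds and first order perturbation theory give $d\Delta_N/dJ\geq-2d|\Lambda|\mathsf m^2$.

Finally, we use the double commutator estimate of Horsch and von der Linden \cite{HL}. With $\mathsf M=\sum_x\sigma^3_x$, the function $\mathsf M\psi_0$ is odd. Therefore
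\[
\Delta_N\|\mathsf M\psi_0\|^2\leq\langle\mathsf M\psi_0,(H-E_0)\mathsf M\psi_0\rangle=\tfrac12\langle\psi_0,[\mathsf M,[H,\mathsf M]]\psi_0\rangle\leq C|\Lambda| .
\]
Since $|\Lambda|^2\mathsf m^2\leq\|\mathsf M\psi_0\|^2=|\Lambda|\sum_xG_N(J,x)$, both bounds in (\ref{gapder}) follow.
\end{proof}

\section{Completing the Proof}

Item (i) was obtained in subsect.~7.1. For the other items we take $J_c$ from (\ref{Jc}). The next statement relates arbitrary translation invariant ground states to those on tori.

\begin{lemma}\label{sand}
For $J\in I$ and $\varpi\in\mathcal G_J$, we have $\varpi(\sigma^3_0\sigma^3_x)\geq0$. Moreover, for $J',J''\in I$,
\begin{align*}
\varpi(\sigma^3_0\sigma^3_x)&\geq\limsup_NG_N(J',x)\quad\text{if }J'<J,\\
\varpi(\sigma^3_0\sigma^3_x)&\leq\liminf_NG_N(J'',x)\quad\text{if }J''>J .
\end{align*}
\end{lemma}
\begin{proof}
Let $V^t$ be obtained from $V$ by adding the translates of $-t\sigma^3_0\sigma^3_x$, attached to a path from $0$ to $x$. For small $|t|$, we have $\|V^t\|_\kappa<\varepsilon$. Let $\varpi_t$ be any limit point of the ground states on tori for $(J,V^t)$. Each of $\varpi,\varpi_t$ minimizes its own energy per site. Adding the two inequalities gives
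\[
t\big(\varpi_t(\sigma^3_0\sigma^3_x)-\varpi(\sigma^3_0\sigma^3_x)\big)\geq0 .
\]
By (\ref{two}) and (\ref{mono}), for small $|t|$ and large $N$ the two-point function for $(J,V^t)$ is nonnegative, at least $G_N(J',x)$, and at most $G_N(J'',x)$. Take $t<0$ for the lower bounds and $t>0$ for the upper bound.
\end{proof}

\subsection{Proving item (ii)}
Let $J<J_c$. Letting $T\to\infty$ in (\ref{two}) and using Lemmas \ref{sharp}(a) and \ref{spec}, we obtain
\[
\mathsf m^2e^{-nh\Delta_N}\leq\langle\sigma^3_0\psi_0,e^{-nh(H-E_0)}\sigma^3_0\psi_0\rangle\leq e^{-\gamma n}
\]
for all $n$. As $\mathsf m\neq0$, the limit $n\to\infty$ gives $\Delta_N\geq\gamma/h$ for each $N\geq N_0$. For $J<J''<J_c$, Lemma \ref{sharp}(a) also gives $G_N(J'',x)\leq e^{-\gamma''|x|}$ for large $N$, with some $\gamma''>0$. Lemma \ref{sand} completes the proof of (ii).

\subsection{Proving item (iii)}
Let $J>J_c$ and $J_1=(J+J_c)/2$. We work at the coupling $J_1$, on the tori of Lemma \ref{sharp}(b). Along a subsequence, the Gibbs states defined by $e^{-T\widetilde H}$ converge to some $\varpi_1\in\mathcal G_{J_1}$.

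Fix $L$, and let $\square$ be the set of vertices of the cells within distance $L$ of $o$. Let $\mathcal E_n$ be the event that at least three clusters meet $\square$ and reach distance $n$ from $o$. The argument of Burton and Keane \cite{BK} shows that
\begin{equation}\label{BK}
\phi(\mathcal E_n)\leq C_L/n,\qquad N,T>4n .
\end{equation}
We recall it. We may assume that $n$ is large compared with $L$. Call $\square$ a trifurcation if all edges inside it are open and its removal leaves at least three clusters which were attached to it and reach distance $n$. Opening the edges inside $\square$ changes probabilities by a factor at most $C_L$. So a trifurcation has probability at least $\phi(\mathcal E_n)/C_L$.

Take of order $n^{d+1}$ disjoint translates of $\square$, centered within distance $n/3$ of $o$. Restrict $\omega$ to the cells within distance $n/2$, and contract each trifurcation to a vertex. Choose a spanning forest and prune it until all its leaves lie on the boundary of this region. Each trifurcation retains degree at least three. Their number is therefore at most the number of boundary vertices, which is at most $Cn^d$. Translation invariance gives (\ref{BK}).

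Let $\mathcal N$ be the number of $x$, $|x|\leq L$, such that the cluster of $(x,0)$ reaches distance $n$ from $o$. All vertical edges of a cell are open with probability at least $c$. By association, $\phi(\mathcal N)\geq c(2L+1)^d\theta_{n+L}$. Outside $\mathcal E_n$, the vertices counted by $\mathcal N$ lie in at most two clusters. They then form at least $\mathcal N^2/2$ connected ordered pairs. Hence
\[
(2L+1)^{-2d}\sum_{|x|,|y|\leq L}\phi\big((x,0)\leftrightarrow(y,0)\big)\geq c\,\theta_{n+L}^2-C_L/n .
\]
We pass to the limit along the tori, and then let $n\to\infty$. This gives (\ref{LRO}) for $\varpi_1$. Applying Lemma \ref{sand} with a coupling between $J_1$ and $J$, we get $\varpi(\sigma^3_0\sigma^3_x)\geq\varpi_1(\sigma^3_0\sigma^3_x)$ for every $\varpi\in\mathcal G_J$. Thus (\ref{LRO}) holds on all of $\mathcal G_J$.

The set $\mathcal G_J$ is a face of the set of translation invariant states, so its extreme points are ergodic. For an ergodic state, the left-hand side of (\ref{LRO}) tends to $\varpi(\sigma^3_0)^2$ as $L\to\infty$, see \cite[Sect.~4.3]{BR}. This proves (iii).

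For $V=0$, items (ii) and (iii) show that $J_c(0)=J_*$. By (\ref{mono}) and (\ref{Jc}), $|J_c(V)-J_c(0)|\leq C\|V\|_\kappa$. After a further decrease of $\varepsilon$, the point $J_c(V)$ lies in the interior of $I$.

\subsection{Proving item (iv)}
Let $J''\in I$, $J''>J_c$. Take $J_c<J_1<J''$ and $\varpi\in\mathcal G_{J_1}$. By (\ref{LRO}), $\sum_x\varpi(\sigma^3_0\sigma^3_x)=\infty$. Since $G_N\geq0$, Lemma \ref{sand} gives $\sum_{x\in\Lambda_N}G_N(J'',x)\to\infty$. By the first bound in (\ref{gapder}), $\Delta_N(J'')\to0$. This is (iv) above $J_c$.

For $J\leq J_c$, the second bound in (\ref{gapder}) gives $\Delta_N(J)^2\leq\Delta_N(J'')^2+C(J''-J)$. Let $N\to\infty$ and then $J''\downarrow J_c$. The proof of Theorem \ref{main} is complete.

\end{document}
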